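\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\dfn}{\textbf}
\newcommand{\jC}{\mathfrak{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lie}{Lie}
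\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Mapping spaces at large primes]{Mapping spaces at large primes,
and the conjectures of Moore and Anick}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the stable homotopy type, at all large primes, of the
mapping spaces in the rigidification of a finite-dimensional simplicial
set: after finitely many suspensions they become wedges of Moore spaces.
This includes the loop space of any finite complex.  As an application
we prove Moore's conjecture on homotopy exponents, for every simply
connected finite complex, at all but finitely many primes.  We also show
that one suspension does not suffice, by constructing a finite complex
for which Anick's conjectured loop space decomposition fails at every
odd prime.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A simplicial set $S$ presents a quasi-category by generators and
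relations, and the mapping spaces of this quasi-category are those of
Lurie's simplicial category $\jC(S)$ \cite{L}.  Dugger and Spivak
\cite{DS} showed that $\jC(S)(a,b)$ is glued together from cubes, one
for each necklace of simplices running from $a$ to $b$.  One would like
to go further and identify the homotopy type.  The difficulty is that
necklaces can be arbitrarily long, so the mapping spaces are usually
infinite-dimensional even when $S$ is finite.  They include the loop
spaces of all finite complexes, and the homology of such a loop space
can have torsion of every order \cite{A1}, \cite{Av}.

In this paper we show that, at primes which are large compared with the
dimension of $S$, homology is the only stable invariant of these
spaces.  The bound on the prime does not depend on the lengths of the
necklaces, so it holds in all degrees at once.

Our main application is to Moore's conjecture on the torsion in the
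homotopy groups of a finite complex, which we prove at all but finitely
many primes.  Anick proposed a product decomposition of loop spaces
which would also have given this.  We show that his decomposition does
not exist in general.

\subsection{The splitting theorem and its applications}
Here are the precise statements.  Throughout, $p$ is an odd prime,
$R=\Z_{(p)}$, and $M(A,n)$ is the Moore space with reduced homology $A$
in degree $n$.

\begin{thm}
\label{th:split}
Let $S$ be a simplicial set of dimension at most $d$, where
$1\leq d\leq 2p-3$.  For all vertices $a,b\in S_0$ there is a $p$-local
equivalence
\[
\Sigma^{d+1}\bigl(\jC(S)(a,b)_+\bigr)\ \simeq\
\bigvee_{n\geq 0} M\bigl(H_n(\jC(S)(a,b);R),\,n+d+1\bigr).
\]
\end{thm}

There are no finiteness or connectivity hypotheses.  The theorem applies
to loop spaces, homotopy fibers and free loop spaces; see
Corollary~\ref{co:loops}.  In particular, if $\dim X\leq 2p-3$ then all
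the reduced powers $\cP^i$ with $i>0$ vanish on $H^*(\Omega X;\F_p)$.
The closest earlier result we know is Anick's theorem \cite{A2} that
$p$th powers vanish in the reduced mod $p$ cohomology of $\Omega X$ when
$X$ is $r$-connected of dimension at most $rp$.

A space has an \dfn{exponent at $p$} if a single power of $p$ kills the
$p$-primary torsion in all of its homotopy groups.  A simply connected
finite complex $X$ is \dfn{elliptic} if $\pi_*(X)\otimes\Q$ is
finite-dimensional, and \dfn{hyperbolic} otherwise.  Moore conjectured
that, for any prime, $X$ has an exponent at that prime if and only if it
is elliptic; see \cite{Se2}.

\begin{thm}
\label{th:moore}
Let $X$ be a simply connected finite complex.
\begin{enumerate}
\item[(a)] If $X$ is hyperbolic, then it has no exponent at any prime
$p\geq 5$ with $2p-3\geq \dim X$.
\item[(b)] For all but finitely many primes $p$, the space $X$ has an
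exponent at $p$ if and only if it is elliptic.
\end{enumerate}
\end{thm}

The elliptic half of (b) is due to McGibbon and Wilkerson \cite{MW}, so
the new statement is (a).  The hyperbolic half has been known for
special classes of spaces, among them torsion-free suspensions
\cite{Se1}, two-cones at large primes \cite{A3}, and various polyhedral
products \cite{HST}.  Stelzer \cite{St} proved it at large primes under
the assumption that $H_*(\Omega X;\Z)$ has no $p$-torsion.  By the
examples mentioned above, that assumption can fail at every prime.  We
do not settle Moore's conjecture at the finitely many primes left out of
(b).

Anick \cite{A4} conjectured that if $X$ is a simply connected finite
complex, then for all but finitely many $p$ the space $\Omega X$ is
$p$-locally a finite type product of spaces of the form
\begin{equation}
\label{eq:list}
S^{2m-1},\qquad \Omega S^{2m+1},\qquad S^{2m+1}\{p^r\},\qquad
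T^{2m+1}\{p^r\}.
\end{equation}
The last two are the retracts of loop spaces of Moore spaces found by
Cohen, Moore and Neisendorfer \cite{CMN1}, \cite{CMN2}.  Cases of the
conjecture are proven in \cite{MW}, \cite{A3} and \cite{SV}.

\begin{thm}
\label{th:anick}
There is a $5$-connected finite complex $X$ of dimension $64$ such that,
for every odd prime $p$,
\begin{enumerate}
\item[(a)] $\Sigma\Omega X$ is not $p$-locally a wedge of Moore spaces;
\item[(b)] $\Omega X$ is not $p$-locally a finite type product of spaces
from the list \eqref{eq:list}.
\end{enumerate}
\end{thm}

The idea behind Theorem~\ref{th:split} is to let $b$ vary.  The chains
on $\jC(S)(a,-)$ form a diagram indexed by $S$, and such a diagram
involves coherences only up to dimension $d$.  We lift it to a diagram
of wedges of Moore spaces, using only maps which never send a Moore
summand into summands of lower degree.  With this restriction the
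$p$-torsion in the stable stems lies too high to obstruct the lifting.
The Yoneda lemma then identifies the lifted diagram with the suspended
mapping spaces.  This argument occupies Sections~\ref{se:background}
through \ref{se:split}.  Theorems~\ref{th:moore} and \ref{th:anick} are
proven in Sections~\ref{se:exponents} and \ref{se:anick}.

\subsection{Notation and terminology}
A simplicial set has dimension at most $d$ if all its simplices above
dimension $d$ are degenerate.  A map of spaces is \dfn{$n$-connected} if
its homotopy fibers are all $(n-1)$-connected, where $(-1)$-connected
means nonempty.

For $n\geq 2$ we take $M(A,n)$ to be a simply connected complex whose
cells, other than the basepoint, lie in dimensions $n$ and $n+1$.
Spheres count as Moore spaces, and $P^n(p^r)=M(\Z/p^r,n-1)$.

We write $\cD(R)$ for the derived quasi-category of $R$, and
$\cD(R)_{\geq k}$ for the full subcategory of complexes with no homology
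below degree $k$.  The reduced $R$-chains of a pointed space $W$ are
denoted $\tC W$.  Limits and colimits in a quasi-category are always
meant in the homotopical sense.

\section{Background on rigidification}
\label{se:background}

This section collects what we need about $\jC$: free diagrams, a lifting
criterion, and a supply of examples.

\subsection{Free diagrams}
\label{se:free}
Let $S\to S'$ be a Joyal equivalence with $S'$ a quasi-category.  The
spaces $\jC(S)(a,b)$ are equivalent to the mapping spaces of $S'$
\cite[2.2.5]{L}, and $\Fun(S,\cE)\simeq\Fun(S',\cE)$ for every
quasi-category $\cE$.  If $\cE$ is cocomplete, evaluation at a vertex
$a$ therefore has a left adjoint $F_a\colon\cE\to\Fun(S,\cE)$, given by
\[ (F_aW)(b)\simeq \jC(S)(a,b)\otimes W. \]
We call $F_aW$ the \dfn{free diagram} on $W$ at $a$.  Colimit-preserving
functors commute with $F_a$.

\begin{lemma}
\label{le:lift}
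Let $d\geq 1$.  Let $\pi\colon\cM\to\cD$ be a functor of
quasi-categories which is essentially surjective and is
$(d-1)$-connected on all mapping spaces.  If $\dim S\leq d$, then every
diagram $S\to\cD$ lifts to $\cM$ up to equivalence.
\end{lemma}

\begin{proof}
By the Quillen equivalence of \cite[2.2.5.1]{L}, we may assume that
$\pi$ is the coherent nerve of a fibration between fibrant simplicial
categories.  Such a fibration lifts equivalences, so it is surjective on
objects.  This lifts the vertices of $S$.

Now proceed by skeleta.  For $j\geq 1$, the category $\jC(\Delta^j)$ is
obtained from $\jC(\partial\Delta^j)$ by freely attaching the cube
$(\Delta^1)^{j-1}$, along its boundary, to the space of maps from $0$ to
$j$ \cite[Section 6]{DS}.  To extend a lift over a $j$-simplex one must
therefore lift this cube, relative to its boundary, through a
$(d-1)$-connected Kan fibration.  This is possible when $j\leq d$.
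\end{proof}

\begin{lemma}
\label{le:pullback}
Let $d\geq 2$, and let $Y\to X\leftarrow Y'$ be maps of CW complexes
with $\dim X\leq d$ and $\dim Y,\dim Y'\leq d-1$.  Then their homotopy
pullback is equivalent to $\jC(S)(a,b)$ for some $S$ of dimension at
most $d$.
\end{lemma}

\begin{proof}
By simplicial approximation we may replace the given maps by maps of
simplicial sets of the same dimensions.  For each edge of $X$, adjoin a
left inverse and a right inverse by pushouts along
$\Lambda^2_0\to\Delta^2$ and $\Lambda^2_2\to\Delta^2$.  This preserves
the homotopy type and the bound on the dimension.  Afterwards $X$ is
Joyal equivalent to a Kan complex.  Set
\[ S=(\Delta^0\star Y)\amalg_Y X\amalg_{Y'}(Y'\star\Delta^0), \]
and let $a$ and $b$ be the first and second cone points.

A diagram of spaces on $S$ consists of a diagram $D$ on $X$, together
with spaces $D(a)$, $D(b)$ and maps $D(a)\to\lim_Y D$ and
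$\colim_{Y'}D\to D(b)$.  Hence $F_a(*)$ restricts on $X$ to the left
Kan extension of the point along $Y\to X$.  This is the diagram of
homotopy fibers of $Y\to X$.  The value of $F_a(*)$ at $b$ is the
colimit of these fibers over $Y'$, which is the homotopy pullback.
\end{proof}

\section{Moore towers}
\label{se:towers}

A map between wedges of Moore spaces can send a high-dimensional summand
into a low-dimensional one.  Such maps involve all the homotopy groups
of spheres, and are invisible to chains.  In this section we exclude
them by means of a filtration, and show that what remains is close to
the derived category.

\medskip

Fix $k\geq 2$.  A \dfn{tower} is a diagram of pointed spaces
$\cdots\to E^{k+2}\to E^{k+1}\to E^k$.

\begin{defn}
A \dfn{Moore tower} is a tower equivalent to one of the form
\[ E^n=\bigvee_{m\geq n}M(A_m,m), \]
where the $A_m$ are $R$-modules and the maps are the inclusions.  We
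write $\cM_k$ for the full subcategory of the quasi-category of towers
spanned by the Moore towers.
\end{defn}

Let $\pi\colon\cM_k\to\cD(R)_{\geq k}$ be the functor $E\mapsto\tC E^k$.

\begin{prop}
\label{pr:towers}
The functor $\pi$ is essentially surjective, and on each mapping space
it is $\min(k-2,\,2p-4)$-connected.
\end{prop}

\begin{proof}
Since $R$ is a principal ideal domain, every complex is equivalent to
the sum of its shifted homology groups.  This gives essential
surjectivity.

Let $E$ and $E'$ be Moore towers, and let $M_m=M(A_m,m)$ be the summands
of $E$.  The left adjoint to evaluation at position $m$ sends $W$ to the
tower which is $W$ in positions $\leq m$ and a point elsewhere.  The
tower $E$ is the coproduct of these free towers on the spaces $M_m$.  It
follows that $\Map(E,E')\to\Map(\pi E,\pi E')$ is the product, over
$m\geq k$, of the composites
\begin{equation}
\label{eq:composite}
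\Map_*(M_m,E'^m)\longrightarrow \Map(\tC M_m,\tC E'^m)
\longrightarrow \Map(\tC M_m,\tC E'^k).
\end{equation}
A product of $j$-connected maps is $j$-connected, so we may consider one
$m$ at a time.

The complex $\tC E'^k$ is the sum of $\tC E'^m$ and a complex with
homology only in degrees below $m$.  The space of maps from $\tC M_m$ to
the latter is contractible.  So the second map in \eqref{eq:composite}
is an equivalence.

Put $W=E'^m$, an $(m-1)$-connected $p$-local space.  The first map in
\eqref{eq:composite} is obtained by applying $\Map_*(M_m,-)$ to
\[
W\longrightarrow\Omega^\infty\Sigma^\infty W\longrightarrow
\Omega^\infty(HR\wedge W).
\]
The left map is $(2m-1)$-connected by Freudenthal's theorem.  The
$p$-local stable stems vanish in degrees strictly between $0$ and
$2p-3$, so the fiber of $\Sigma^\infty W\to HR\wedge W$ has no homotopy
below degree $m+2p-3$.  Thus the right map is $(m+2p-3)$-connected.
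Since $M_m$ has dimension at most $m+1$, the first map in
\eqref{eq:composite} is $\min(m-2,\,2p-4)$-connected.  As $m\geq k$,
this completes the proof.
\end{proof}

\begin{remark}
Using a gap in homotopy groups to compare topology with algebra is an
old idea.  It underlies Dwyer's tame homotopy theory \cite{Dw}, and also
Franke's algebraicity theorem \cite{PP}, which suggested
Proposition~\ref{pr:towers}.  The point here is that the objects may
have homology in arbitrarily many degrees.  Only the level of coherence
is bounded.
\end{remark}

\section{The splitting of mapping spaces}
\label{se:split}

We now combine the last two sections to prove the splitting theorem, and
record some special cases.

\begin{proof}[Proof of Theorem~\ref{th:split}]
Put $k=d+1$, and let $D=F_a(S^k)$ be the free diagram of pointed spaces
on the $k$-sphere at $a$.  Thus
\[ D(b)\simeq\Sigma^k\bigl(\jC(S)(a,b)_+\bigr). \]
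The diagram $\tC D$ takes values in $\cD(R)_{\geq k}$, and it is the
free diagram on $R[k]$ at $a$.  Let $\iota\in H_k(\tC D(a))$ be its
generator.

Since $\min(k-2,\,2p-4)\geq d-1$, Proposition~\ref{pr:towers} and
Lemma~\ref{le:lift} give a diagram $E\colon S\to\cM_k$ and an
equivalence of diagrams $\phi\colon\tC E^k\to\tC D$.  The space $E^k(a)$
is $(k-1)$-connected and $p$-local.  By the Hurewicz theorem there is a
map $S^k\to E^k(a)$ representing $\phi^{-1}(\iota)$.  As $D$ is free,
this extends to a map of diagrams $f\colon D\to E^k$.

The composite $\phi\circ\tC f$ is an endomorphism of the free diagram
$\tC D$ which fixes $\iota$.  It is therefore homotopic to the identity,
and so $\tC f$ is an equivalence.  Hence $D(b)\to E^k(b)$ is a map of
simply connected spaces inducing an isomorphism on $R$-homology.  Its
target is a wedge of $p$-local Moore spaces, whose homology groups must
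be those in the statement.
\end{proof}

\begin{cor}
\label{co:loops}
Let $2\leq d\leq 2p-3$, and let $W$ be one of the following:
\begin{enumerate}
\item[(a)] the loop space of a CW complex of dimension at most $d$;
\item[(b)] a homotopy fiber of a map of CW complexes $Y\to X$, where
$\dim Y<d$ and $\dim X\leq d$;
\item[(c)] the free loop space of a CW complex of dimension at most
$d/2$.
\end{enumerate}
Then $\Sigma^{d+1}(W_+)$ is $p$-locally a wedge of Moore spaces, and
$\cP^i$ acts trivially on $H^*(W;\F_p)$ for every $i>0$.
\end{cor}

\begin{proof}
Each $W$ is a homotopy pullback of the kind in Lemma~\ref{le:pullback};
for (c), use two copies of the diagonal $X\to X\times X$.  The reduced
powers commute with suspension and vanish on a wedge of Moore spaces.
\end{proof}

\begin{ex}
Let $X=\Sigma\mathbb{C}P^p$, which has dimension $2p+1$.  Then
$\mathbb{C}P^p$ is a stable retract of $\Omega X$, so $\cP^1$ is nonzero
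on $H^*(\Omega X;\F_p)$.  The bound $2p-3$ in Theorem~\ref{th:split}
therefore cannot be raised to $2p+1$, however many suspensions are
allowed.
\end{ex}

\section{Homotopy exponents}
\label{se:exponents}

In this section we prove Theorem~\ref{th:moore}.  Given a class
$S^n\to\Omega X$ of infinite order, the splitting theorem provides a
stable map back to $S^n$.  If the composite has degree not too divisible
by $p$, then torsion of high order in $\pi_*(S^n)$ survives in
$\pi_*(\Omega X)$.  So our first task is to bound the divisibility of
the Hurewicz map.  The bound holds for all loop spaces.

\begin{prop}
\label{pr:hurewicz}
Let $X$ be a simply connected space, let $n\geq 1$, and put
$s=\lfloor n\log_p 2\rfloor$.  There is a homomorphism
\[ \rho\colon H_n(\Omega X;R)\longrightarrow\pi_n(\Omega X)\otimes R \]
such that $\rho(h(\alpha))=p^{s+1}\alpha$ for all
$\alpha\in\pi_n(\Omega X)$, where $h$ is the Hurewicz map.
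\end{prop}

For spectra, bounds which are linear in $n$ were obtained by Mathew
\cite{Ma}.  Our proof uses the logarithm and exponential of the
Malcev--Lazard correspondence, keeping track of denominators.

\subsection{Logarithms in free groups}
\label{se:log}
Fix an integer $N\geq 1$.  For a free group $F$, let $A(F)$ be the
quotient of $\Q[F]$ by the $(N+1)$st power of its augmentation ideal.
Let $I\subseteq A(F)$ be the image of the augmentation ideal of $R[F]$.
Let $\fg(F)\subseteq A(F)$ be the Lie $\Q$-algebra generated by the
elements $\log g$, for $g\in F$.  Define
\[
L(F)=\fg(F)\cap I,\qquad \Gamma(F)=\exp(\fg(F))\cap(1+I).
\]
Then $L(F)$ is an $R$-module, and $\Gamma(F)$ is a group by the
Baker--Campbell--Hausdorff formula.  Both are functorial for arbitrary
homomorphisms of free groups.  Put $\Gamma_j(F)=\Gamma(F)\cap(1+I^j)$,
and write $\gamma_jF$ for the lower central series of $F$.

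\begin{lemma}
\label{le:magnus}
The natural map $F\to\Gamma(F)$ sends $\gamma_jF$ into $\Gamma_j(F)$.
For $1\leq j\leq N$ it induces an isomorphism
\[
(\gamma_jF/\gamma_{j+1}F)\otimes R\ \cong\ \Gamma_j(F)/\Gamma_{j+1}(F).
\]
\end{lemma}

This follows from classical facts about free groups, and we postpone the
proof to Appendix~\ref{se:appendix}.

\begin{proof}[Proof of Proposition~\ref{pr:hurewicz}]
Model $X$ by a simplicial set with trivial $1$-skeleton, and let $G$ be
its Kan loop group.  This is a degreewise free simplicial group with
$G_0$ trivial.  Curtis's theorem \cite{C} says that, for a connected
free simplicial group, $\gamma_jG$ is $\lceil\log_2 j\rceil$-connected.
Take $N=2^n$.  Then $G\to G/\gamma_{N+1}G$ is an isomorphism on $\pi_n$.

Apply the constructions of Section~\ref{se:log} degreewise.
Lemma~\ref{le:magnus} and the five lemma show, by induction on $j$, that
$G/\gamma_jG\to\Gamma(G)/\Gamma_j(G)$ induces $p$-localization on
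homotopy groups for $j\leq N+1$.  Since $\Gamma_{N+1}(G)$ is trivial, we
obtain
\[ \pi_n(\Gamma(G))\cong\pi_n(\Omega X)\otimes R. \]

Now consider the maps of pointed simplicial sets
\[
\lambda\colon G\to L(G),\quad g\mapsto p^s\log g,
\qquad\qquad
\epsilon\colon L(G)\to\Gamma(G),\quad \xi\mapsto\exp(p\xi).
\]
The first is well defined because $p^s/i\in R$ for $1\leq i\leq N$.  The
second is well defined because $p^i/i!\in R$ for all $i$.  Their
composite sends $g$ to $g^{p^{s+1}}$, so it induces multiplication by
$p^{s+1}$ on $\pi_n$.

Since $L(G)$ is a simplicial $R$-module, $\lambda$ factors through the
reduced free $R$-module on $G$.  On $\pi_n$ this factors $\lambda_*$ as
the Hurewicz map followed by a homomorphism
$H_n(G;R)\to\pi_n(L(G))$.  Let $\rho$ be the composite of this
homomorphism with $\epsilon_*$.
\end{proof}

We will also use a theorem of Gray \cite{G} on desuspending the image of
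$J$.  It says that for each odd prime $p$ and each $m\geq 1$ there is a
$p$-primary torsion class in $\pi_*(S^{2m+1})$ whose stabilization has
order $p^m$.

\begin{thm}
\label{th:order}
Let $X$ be a simply connected finite complex of dimension at most
$2p-3$, and suppose that $\pi_{n+1}(X)\otimes\Q\neq 0$.  If
\[
\nu=\Bigl\lfloor\frac{n-1}{2}\Bigr\rfloor-\lfloor n\log_p2\rfloor-1
\]
is positive, then $\pi_*(X)$ contains an element of order $p^\nu$.
\end{thm}

\begin{proof}
The group $\pi_n(\Omega X)$ is finitely generated and infinite.  Choose
$\alpha\in\pi_n(\Omega X)$ and an $R$-linear map
$\psi\colon\pi_n(\Omega X)\otimes R\to R$ with $\psi(\alpha)=1$.  With
$\rho$ and $s$ as in Proposition~\ref{pr:hurewicz}, the homomorphism
$\psi\rho\colon H_n(\Omega X;R)\to R$ sends $h(\alpha)$ to $p^{s+1}$.

By Corollary~\ref{co:loops}, the spectrum $\Sigma^\infty(\Omega X)_+$ is
$p$-locally a wedge of Moore spectra.  Every homomorphism of abelian
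groups is realized by a map of Moore spectra.  Hence there is a stable
map $f\colon\Sigma^\infty\Omega X\to S^n_{(p)}$ inducing $\psi\rho$ on
$H_n$.  The composite $f\circ\Sigma^\infty\alpha$ has degree $p^{s+1}$.

Let $m=\lfloor(n-1)/2\rfloor$.  Suspending Gray's class if $n$ is even,
we obtain a $p$-primary torsion class $\theta\in\pi_*(S^n)$ whose
stabilization has order $p^m$.  Then $\alpha_*(\theta)$ is a $p$-primary
torsion class in $\pi_*(\Omega X)$.  Stabilizing and applying $f$ sends
it to $p^{s+1}$ times the stabilization of $\theta$, which has order
$p^{m-s-1}=p^\nu$.  So the order of $\alpha_*(\theta)$ is finite and
divisible by $p^\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moore}]
If $X$ is hyperbolic then $\pi_{n+1}(X)\otimes\Q\neq 0$ for infinitely
many $n$.  For $p\geq 5$ we have $\log_p2<1/2$, so the number $\nu$ of
Theorem~\ref{th:order} tends to infinity with $n$.  This proves (a).

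If $X$ is elliptic, then by \cite{MW} the space $\Omega X$ is
$p$-locally a finite product of odd spheres and loop spaces of odd
spheres, for all but finitely many $p$.  Odd spheres have exponents at
all odd primes \cite{T}.  Together with (a), this proves (b).
\end{proof}

\section{Loop space decompositions}
\label{se:anick}

The goal of this section is Theorem~\ref{th:anick}.  We first find a
property of the cohomology ring which would follow from Anick's
conjecture.  We then show that it fails when a mod $p$ homology class of
a suitable kind commutes with its Bockstein.  Finally we build one
finite complex in which this happens for every odd $p$.

\medskip

We use two standard splittings, for which see \cite{N}.  The first is
the natural James splitting
$\Sigma\Omega\Sigma V\simeq\bigvee_{j\geq1}\Sigma V^{\wedge j}$.  The
second says that, for $p$ odd and $r\leq r'$, a smash product of simply
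connected Moore spaces $P^i(p^r)\wedge P^j(p^{r'})$ is equivalent to
$P^{i+j}(p^r)\vee P^{i+j-1}(p^r)$.

\begin{lemma}
\label{le:vanish}
Let $V$ be a simply connected, finite type wedge of spheres and spaces
$P^n(p^r)$.  If $x\in H^{2m}(\Omega\Sigma V;R)$ and $px=0$, then
$x^p=0$.
\end{lemma}

\begin{proof}
We may assume $m>0$.  By the two splittings, $\Sigma\Omega\Sigma V$ is a
wedge of Moore spaces.  The mod $p$ reduction of $x^p$ is the value of
$\cP^m$ on the reduction of $x$, so it vanishes.  Thus $x^p$ is
divisible by $p$.

Write $V=V'\vee V''$, where $V'$ consists of the summands $P^n(p)$.
Since $\Omega\Sigma V''$ is a retract of $\Omega\Sigma V$, we have
$H^*(\Omega\Sigma V;R)=H\oplus J$, where
$H\cong H^*(\Omega\Sigma V'';R)$ is a subring and $J$ is an ideal.  The
splittings show that $pJ=0$, and that in each degree $H$ is a sum of
copies of $R$ and of groups $\Z/p^r$ with $r\geq2$.

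The component of $x$ in $H$ is killed by $p$, and so it is also
divisible by $p$.  Its square is therefore zero, and it follows that
$x^p\in J$.  An element of $J$ which is divisible by $p$ in $H\oplus J$
is zero.
\end{proof}

The next argument is modelled on the higher Bocksteins of $p$th powers
studied in \cite{Br} and \cite{CMN1}.

\begin{lemma}
\label{le:nonvanish}
Let $X$ be simply connected, let $m\geq2$, and let
$g\colon P^{2m}(p)\to\Omega X$ be a pointed map.  Let
$u,v\in H_*(\Omega X;\F_p)$ be the images of the generators in degrees
$2m-1$ and $2m$.  If $u\neq0$ and $uv=vu$, then there is a class
$x\in H^{2m}(\Omega X;R)$ with $px=0$ and $x^p\neq0$.
\end{lemma}

\begin{proof}
Model $\Omega X$ by a reduced simplicial group, and let $C$ be its
normalized $R$-chains.  This is a differential graded algebra with
$C_0=R$, and its Alexander--Whitney diagonal $\Delta$ is multiplicative
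\cite{EM}.  Represent $g$ on a model of $P^{2m}(p)$ with trivial
$(2m-2)$-skeleton.  Then $u$ and $v$ are represented by chains, given
the same names, with
\[
\partial u=0,\qquad \partial v=pu,\qquad
\Delta v=v\otimes1+1\otimes v.
\]
The last identity holds for degree reasons in the model of $P^{2m}(p)$.

Since $u\neq0$ in mod $p$ homology, there is a cochain $\eta$ such that
$\eta(u)$ is a unit and $\delta\eta\equiv0\pmod p$.  Put
$x=\delta\eta/p$.  This is a cocycle whose class is killed by $p$, and
$x(v)$ is a unit.

Choose a chain $b$ with $\partial b\equiv[v,u]\pmod p$.  We have
\[
\sum_{i=0}^{p-1}v^iuv^{p-1-i}\equiv\ad_v^{p-1}(u)\equiv
\partial\bigl(\ad_v^{p-2}(b)\bigr)\pmod p,
\]
and $\partial(v^p)$ is $p$ times the sum on the left.  So the chain
\[ \zeta=v^p-p\,\ad_v^{p-2}(b) \]
satisfies $\partial\zeta\equiv0\pmod{p^2}$.

Now evaluate the cochain $x^p=x^{\otimes p}\circ\Delta^{(p)}$ on
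$\zeta$, where $\Delta^{(p)}\colon C\to C^{\otimes p}$ is the iterated
diagonal.  As $v$ is primitive and of even degree, we have
$x^p(v^p)=p!\,x(v)^p$.  Moreover $x^p$ vanishes on every commutator
$[v,w]$.  Indeed, $\Delta^{(p)}[v,w]$ is a sum of tensors having some
factor of the form $[v,w']$.  If such a factor has degree $2m$, then
$w'$ is a scalar and the factor is zero.  Since $p\geq3$, we conclude
that
\[ x^p(\zeta)=p!\,x(v)^p\not\equiv0\pmod{p^2}. \]
A coboundary would vanish on $\zeta$ modulo $p^2$.  So $x^p\neq 0$ in
cohomology.
\end{proof}

\subsection{Construction of the complex}
\label{se:construction}
We start from a finitely presented ring with $p$-torsion for every $p$.
Encoding such a ring in loop space homology goes back to \cite{A1} and
\cite{Av}.  Our way of making the resulting classes commute is borrowed
from Abels's groups of triangular matrices \cite{Ab}.

Let
\[ \Lambda=\Z\langle t,y,z\rangle/(yt-ty-t^2,\ yz,\ zy), \]
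with all three generators in degree $14$.  Put $w_p=zt^{p+1}z$.

\begin{lemma}
\label{le:ring}
We have $pw_p=0$ in $\Lambda$, and $w_p\neq0$ in $\Lambda/p$.
\end{lemma}

\begin{proof}
The first relation gives $yt^p-t^py=pt^{p+1}$.  Multiplying by $z$ on
both sides gives $pw_p=0$.  Next, let $\Lambda$ act on $\F_p[\tau]$ as
follows: $t$ is multiplication by $\tau$, $y$ is $\tau^2\,d/d\tau$, and
$z$ sends a polynomial to its coefficient of $\tau^{p+1}$, regarded as a
constant.  The three relations hold, and $w_p$ sends $\tau^{p+1}$ to
$1$.
\end{proof}

For the rest of the paper $a$ and $b$ range over the generators $t,y,z$.
Brackets denote Samelson products in $\pi_*(\Omega-)$ and graded
commutators in $H_*(\Omega-)$.  The Samelson product is bilinear,
satisfies the Jacobi identity, and is sent to the commutator by the
Hurewicz map \cite[Chapter X]{W}.  A class in $\pi_j(\Omega-)$ is killed
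by attaching a $(j+2)$-cell.

Let $B$ be a wedge of three $15$-spheres, indexed by the generators.  In
the loop space of $(B\times B)\vee S^{20}$, each generator $a$ gives
classes $a_1$ and $a_3$ of degree $14$, one from each copy of $B$.  The
sphere $S^{20}$ gives a class $c$ of degree $19$.  For a noncommutative
polynomial $w$ in $t,y,z$, let $w\cdot c$ be the result of substituting
$\ad(a_1)$ for each generator $a$ and applying this operator to $c$.

Form $Z$ from $(B\times B)\vee S^{20}$ by attaching three $35$-cells to
kill the classes $[a_1+a_3,c]$, and three $49$-cells to kill the classes
$r\cdot c$, where $r$ runs over the relators of $\Lambda$.  All six
classes die when $S^{20}$ is collapsed.  So the collapse map extends to
a retraction
\[ (q_1,q_3)\colon Z\longrightarrow B\times B. \]

Now build $X$ in three steps.
\begin{enumerate}
\item Start with $Z\times B$.  Write $a_2$ for the classes coming from
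the new copy of $B$, and regard $Z$ as the subspace $Z\times*$.
\item Attach $Z\times S^{15}$ along the map
$(\id,q_1)\colon Z\times *\to Z\times B$, and attach $Z\times S^6$ along
$(\id,q_3)$.  The two new spheres give classes $e$ and $f$, of degrees
$14$ and $5$.
\item Attach a $21$-cell to kill $c-[e,f]$.
\end{enumerate}
Up to homotopy $X$ is a $5$-connected finite complex of dimension $64$.
It does not depend on $p$.  The following relations hold in
$H_*(\Omega X)$:
\begin{equation}
\label{eq:relations}
\begin{gathered}
{[a_i,b_j]}=0\quad(i\neq j),\qquad [c,a_2]=[c,e]=[c,f]=0,\\
[a_1+a_2,e]=[a_3,e]=0,\qquad [a_1,f]=[a_2+a_3,f]=0,\\
[a_1+a_3,c]=0,\qquad r\cdot c=0,\qquad c=[e,f].
\end{gathered}
\end{equation}
Those in the first two lines come from the products used in the
construction.

\begin{lemma}
\label{le:detect}
If $w\neq0$ in $\Lambda/p$, then $w\cdot c\neq0$ in
$H_*(\Omega X;\F_p)$.
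\end{lemma}

This is proven in Appendix~\ref{se:appendix}, by representing
\eqref{eq:relations} in $3\times3$ matrices over $\Lambda/p$.

\begin{prop}
\label{pr:class}
For every odd prime $p$ there is a class $x\in H^*(\Omega X;R)$ of even
degree with $px=0$ and $x^p\neq0$.
\end{prop}

\begin{proof}
The polynomials $w$ with $w\cdot c=0$ in $\pi_*(\Omega Z)$ form a left
ideal.  By the Jacobi identity the operators $\ad(a_3)$ commute with the
operators $\ad(b_1)$.  Since $[a_1,c]=-[a_3,c]$, we get
\[ (wa)\cdot c=-[a_3,\,w\cdot c]. \]
So the ideal is two-sided.  It contains the relators of $\Lambda$, and
hence by Lemma~\ref{le:ring} it contains $pw_p$.

Thus $w_p\cdot c\in\pi_*(\Omega Z)$ is killed by $p$.  Its degree
$19+14(p+3)$ is odd; call it $2m-1$.  The class maps to zero under
$(q_1,q_3)$.  Because $(q_1,q_3)$ has a section, the homotopy groups of
its homotopy fiber inject into those of $Z$.  So our class lifts to a
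class on the fiber which is killed by $p$.  It therefore extends to a
map $g\colon P^{2m}(p)\to\Omega Z$ whose composites with $\Omega q_1$
and $\Omega q_3$ are null.

Compose $g$ with $\Omega Z\to\Omega X$, and let $u$ and $v$ be the
resulting classes in $H_*(\Omega X;\F_p)$.  Then $u=w_p\cdot c$, which
is nonzero by Lemmas~\ref{le:ring} and \ref{le:detect}.  By
Lemma~\ref{le:nonvanish} it remains to show that $uv=vu$.

The product $Z\times B$ shows that $v$ commutes with each $a_2$.  In the
loop space homology of $Z\times S^{15}$, the class $e$ commutes with the
top class of $g$.  That class maps to $v$ under $(\id,q_1)$, because
$\Omega q_1\circ g$ is null.  So $v$ commutes with $e$, and in the same
way it commutes with $f$.

Let $K$ be the subalgebra generated by $e$, $f$ and the classes $a_2$.
It contains $c=[e,f]$.  It is preserved by each $\ad(a_1)$, since
\[ [a_1,b_2]=0,\qquad [a_1,e]=-[a_2,e],\qquad [a_1,f]=0. \]
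Hence $u\in K$, and so $u$ commutes with $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:anick}]
Work $p$-locally.  We claim that $\Sigma\Omega X$ is not a retract of
$\Sigma V$ for any $V$ as in Lemma~\ref{le:vanish}.  If it were, then
$\Omega X$, which is a retract of $\Omega\Sigma\Omega X$, would be a
retract of $\Omega\Sigma V$.  Its cohomology ring would embed in that of
$\Omega\Sigma V$, and Proposition~\ref{pr:class} would contradict
Lemma~\ref{le:vanish}.  Since $\Sigma\Omega X$ is $5$-connected and of
finite type, the claim proves (a).

Suppose that $\Omega X$ were a finite type product of spaces from
\eqref{eq:list}.  Each factor is $4$-connected, and is a retract of
$\Omega\Sigma V_i$ for a simply connected sphere or Moore space $V_i$
\cite{CMN1}, \cite{CMN2}.  The suspension of a product is the wedge of
the suspended smash products of its factors.  By the two splittings
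recalled at the start of this section, $\Sigma\prod_i\Omega\Sigma V_i$
is therefore of the form $\Sigma V$.  This contradicts the claim, and
proves (b).
\end{proof}

\appendix

\section{Postponed proofs}
\label{se:appendix}

It remains to prove Lemmas~\ref{le:magnus} and \ref{le:detect}.

\subsection{The Magnus embedding}
Let $F$ be free on elements $x_i$, and put $X_i=x_i-1$.  Let $T_j$ be
the degree $j$ part of the free associative ring on the $X_i$, and let
$\Lie_j\subseteq T_j$ be the group of Lie polynomials.  We use the
following classical facts \cite[Chapter 5]{MKS}.  The ring $\Z[F]$,
modulo the $(N+1)$st power of its augmentation ideal, is
$\bigoplus_{j\leq N}T_j$.  The group $\Lie_j$ is a direct summand of
$T_j$.  Finally, for $g\in\gamma_jF$ the element $g-1$ has no terms
below degree $j$, and taking its degree $j$ term gives an isomorphism
$\gamma_jF/\gamma_{j+1}F\cong\Lie_j$.

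\begin{proof}[Proof of Lemma~\ref{le:magnus}]
The first statement is clear from the above.  Taking the degree $j$ term
of $g-1$ embeds $\Gamma_j(F)/\Gamma_{j+1}(F)$ in $T_j\otimes R$.  We
must show that the image is $\Lie_j\otimes R$.

By the Baker--Campbell--Hausdorff formula, $\fg(F)$ is generated by the
elements $\log x_i$.  These agree with the $X_i$ up to terms of higher
degree.  So the lowest term of any nonzero element of $\fg(F)$ is a
rational Lie polynomial in the $X_i$.  As $g-1$ and $\log g$ have the
same lowest term, the image lies in
$(\Lie_j\otimes\Q)\cap(T_j\otimes R)=\Lie_j\otimes R$.

The image contains $\Lie_j$, which comes from $\gamma_jF$.  If $\ell$ is
prime to $p$ and $g\in\Gamma_j(F)$, then
\[
\exp\Bigl(\frac1\ell\log g\Bigr)=\sum_i\binom{1/\ell}{i}(g-1)^i
\]
also lies in $\Gamma_j(F)$, because the binomial coefficients lie in
$R$.  So the image is closed under division by $\ell$, and it is all of
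$\Lie_j\otimes R$.
\end{proof}

\subsection{A matrix representation}
We use the models of Adams and Hilton \cite{AH}.  For a complex built
from a point by attaching cells of dimension at least $3$, the chain
algebra of its loop space is quasi-isomorphic to a free algebra with one
generator of degree $k-1$ for each $k$-cell.  The model can be built one
cell at a time.  The differential of a new generator is a cycle
representing the Hurewicz image of the adjoint of the attaching map.

Let $\Theta$ be a graded algebra with zero differential.  It follows
that a map from the model to $\Theta$ extends over a new $k$-cell
whenever it sends this homology class to zero.  In particular, it always
extends if $\Theta_{k-2}=0$.

\begin{proof}[Proof of Lemma~\ref{le:detect}]
Let $Z'=B\vee B\vee S^{20}\subseteq Z$.  We may take all the other cells
of $Z$ to be attached to $Z'$; they have dimensions $30$, $35$ and $49$.
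Deform $(\id,q_1)$ and $(\id,q_3)$ so that they carry $Z'$ into
$Z'\vee B$.  Then $X$ is built in three stages.  The first is a wedge of
spheres, corresponding to the classes $a_1,a_2,a_3,c,e,f$.  The second
consists of one cell for each relation in \eqref{eq:relations}, attached
to this wedge.  The remaining cells are the products of a cell of $Z$
outside $Z'$ with a cell of dimension $15$ or $6$.  Their dimensions are
\[ k=36,\ 41,\ 45,\ 50,\ 55,\ 64. \]

Let $\Theta$ be the algebra of upper triangular $3\times3$ matrices over
$\Lambda/p$.  Grade it so that the matrix units $E_{12}$, $E_{23}$ and
$E_{13}$ have degrees $14$, $5$ and $19$.  On the first stage define a
map to $\Theta$ by
\[
a_i\mapsto aE_{ii},\qquad e\mapsto E_{12},\qquad f\mapsto E_{23},\qquad
c\mapsto E_{13}.
\]
This sends $w\cdot c$ to $wE_{13}$, so it respects the relations
$r\cdot c=0$.  The other relations in \eqref{eq:relations} follow
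directly from the multiplication of matrix units.  Hence the map extends
over the second stage.

The algebra $\Theta$ is concentrated in degrees congruent to $0$ or $5$
modulo $14$.  For the cells of the third stage, $k-2$ is congruent to
$1$, $6$ or $11$.  So the map extends over these cells as well.  Passing
to mod $p$ homology gives a ring homomorphism
$H_*(\Omega X;\F_p)\to\Theta$ which sends $w\cdot c$ to $wE_{13}$.  This
is nonzero when $w\neq0$ in $\Lambda/p$.
\end{proof}

\end{document}
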